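\documentclass[12pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\def\F{\mathbf F}\def\P{\mathbf P}\def\E{\mathbf E}\def\eps{\epsilon}
\def\SL{\operatorname{SL}}\def\SU{\operatorname{SU}}\def\Sp{\operatorname{Sp}}
\def\Hom{\operatorname{Hom}}\def\End{\operatorname{End}}\def\cost{\operatorname{cost}}
\newcommand\gen[1]{\langle#1\rangle}

\begin{document}
\title[Classical groups with a generator of small degree]{Diameter of classical groups with a generator of small degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a quasisimple classical group of dimension $n$ over $\F_q$, and let $X$ be a generating set containing an element $g\ne1$ such that $g-1$ has rank at most $n^c$. We prove that the Cayley graph has diameter at most $(n\log q)^C$, where $c,C>0$ are absolute constants. This was previously known for rank $1$. It follows that Babai's conjecture holds for three random generators of any classical group over a bounded field, the orthogonal groups included. One ingredient is a polynomial Freiman--Ruzsa theorem for sums of dilates in $\F_p^N$ whose constant does not depend on $p$.
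\end{abstract}
\maketitle

\section{Introduction}

If $X$ generates a finite group $G$, write $\ell_X(G)$ for the least $L$ such that every element of $G$ is a word of length at most $L$ in $X\cup X^{-1}$. Babai's conjecture \cite{BS} asserts that $\ell_X(G)\le(\log|G|)^{O(1)}$ when $G$ is nonabelian and simple. It is a theorem for groups of Lie type of bounded rank \cite{Hel,BGT,PS}. For classical groups of dimension $n$ over an arbitrary field $\F_q$, the best general bound is $q^{O(n(\log n)^2)}$ \cite{HMPQ}. See \cite{EMST} for a recent account.

The \emph{degree} of a linear transformation $g$ is the rank of $g-1$. Pyber has suggested attacking the conjecture in three parts (see \cite{EJ,E}):
\begin{enumerate}
\item produce a nontrivial element of degree at most $(1-\eps)n$;
\item from such an element, produce one of minimal degree;
\item from an element of minimal degree, produce the whole group.
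\end{enumerate}
The model is the theorem of Babai, Beals, and Seress \cite{BBS} for alternating groups. For arbitrary generating sets of classical groups, progress has so far concerned part (3). Work of Halasi \cite{H} and of Garonzi, Halasi, and Somlai \cite{GHS} culminated in the following result.

\begin{theorem}[Eberhard {\cite[Theorem 1.2]{E}}]\label{thm:E}
Let $G$ be $\SL_n(q)$, $\SU_n(\sqrt q)$, $\Sp_n(q)$, or, for even $q$, $\mathrm O_n^\pm(q)$, with $n\ge6$. If $X$ generates $G$ and contains a transvection, then $\ell_X(G)\le(n\log q)^{O(1)}$.
\end{theorem}

This says nothing about elements of degree $2$ or more. In particular it leaves part (3) open for the groups $\Omega_n^\varepsilon(q)$, which have no transvections. We prove the following.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Let $G$ be a quasisimple group of one of the forms
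\[
\SL_n(q),\qquad \SU_n(\sqrt q),\qquad \Sp_n(q),\qquad \Omega_n^\varepsilon(q)\quad(q\text{ odd if }n\text{ is odd}).
\]
Let $X$ be a generating set for $G$ containing a nontrivial element of degree at most $\max(2,n^c)$. Then
\[
\ell_X(G)\le(n\log q)^C.
\]
\end{theorem}

Thus part (3) holds for all classical groups, and part (2) holds for elements of degree up to $n^c$, with no restriction on $q$. We do not obtain part (2) in full: the range from $n^c$ to $(1-\eps)n$ remains open. Theorem~\ref{thm:E} is used at the end of the proof, in the non-orthogonal cases.

Suppose $\log q<c'n/\log^2n$ for a small constant $c'$. By \cite[Theorem 1.1]{EJ}, with probability at least $1-e^{-c'n}$ some word of length $n^{O(\log q)}$ in three random elements of $G$ has minimal degree, which is at most $2$. Random elements generate $G$ with high probability \cite{KL}. We obtain the following corollary, which is new for orthogonal groups.

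\begin{corollary}
Let $G$ be as in Theorem~\ref{thm:main}, with $\log q<c'n/\log^2n$, and let $X$ consist of three independent uniformly random elements. Then $\ell_X(G)\le n^{O(\log q)}$ with probability tending to $1$ as $n\to\infty$.
\end{corollary}

The idea of the proof is that an element of small degree acts on a vector by adding to it a vector that is almost independent of it. If the entropy of a random walk with such steps stops growing, then the walk has small additive doubling. We show that it is then also almost invariant under all scalars in $\F_p$, where $p$ is the characteristic, and we apply the next theorem. Here $H$ is Shannon entropy and $d$ is the entropic Ruzsa distance, with a subspace standing for the uniform distribution on it.

\begin{theorem}\label{thm:pfr}
Let $A$ be a random variable in a finite-dimensional $\F_p$-space, and let $A'$ be an independent copy. Suppose $H(A+\lambda A')\le H(A)+\kappa$ for all $\lambda\in\F_p$. Then $d(A,E)=O(\kappa)$ for some subspace $E$. The implied constant does not depend on $p$.
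\end{theorem}

For bounded $p$ this is the theorem of Gowers, Green, Manners, and Tao \cite{GGMT1,GGMT2}, whose constant grows with $p$. We follow their scheme of repeatedly decreasing the doubling, but we get the decrease from Strassen's algorithm \cite{Str}.

Several other ideas are borrowed. The pairings between conjugates that we keep track of are the matrix analogue of the weights in the transvection graph of \cite{H,GHS,E}. The gap argument in Lemma~\ref{lem:rigid} is a form of the pivot argument of sum-product theory \cite{GK,Hel}. Lemma~\ref{lem:HN} is a Harder--Narasimhan argument, related to results on almost invariant subspaces \cite{Wag}. The conditioning in Proposition~\ref{prop:large} is a version of the correlation rounding of \cite{RT}.

\section{Bounded rank and conventions}

If words of length $L$ cover $G/Z(G)$, then $\ell_X(G)=O(nL)$, by Schreier's lemma and $|Z(G)|\le n$. For bounded $n$, words of length $(\log|G|)^{O(1)}$ cover $G/Z(G)$ \cite{BGT,PS}. We may therefore assume that $n$ is large.

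Let $K=\F_q$ and $V=K^n$. Fix $g\in X$ of degree $r$, where $1\le r\le\rho=n^c$, and put $e=g-1$. Implied constants are absolute and do not depend on $c$. We choose $c$ last and then take $n$ large, so that $\rho^{O(1)}$ is smaller than every fixed power of $n$ that occurs. Put
\[
\Delta=\log|V|,\qquad \Lambda=n\Delta,\qquad D_L=\{aga^{-1}:a\in B_L\},
\]
where $B_L$ is the set of elements of $X$-length at most $L$. An element, set, or distribution is \emph{short} if it is supported in $B_L$ for some $L=\Lambda^{O(1)}$. After discarding redundant generators, $|X|=O(\Lambda)$.

If $G$ is not $\SL_n(q)$, let $W=V$ and let $f$ be the invariant sesquilinear form, linear in the first variable. If $G=\SL_n(q)$, let $W=V\oplus V^*$ with its natural symmetric form $f$. In this case a subspace of $W$ always means the sum of a subspace of $V$ and a subspace of $V^*$, linear maps preserve the two summands, and pairings vanish on $V\times V$ and $V^*\times V^*$. The roles of $V$ and $V^*$ are then symmetric.

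A \emph{pure} vector is a nonzero vector in a summand of $W$. Let $Z$ be the group of scalars on $V$ whose action on $W$ preserves $f$. Write $U_y=[W,y]$ and $U=U_g$. We use three standard facts.
\begin{enumerate}
\item[(F1)] The $\F_p$-span of $G$ in $\End(W)$ is the product of the $K$-endomorphism rings of the summands. Hence, for $Y\le W$, the $G$-invariant subgroups of $\Hom(Y,W)$ are those of the form $\{s:s|_{Y_0}=0\}$ with $Y_0\le Y$.
\item[(F2)] If $Y,Y'\le W$ have dimension at most $n/100$, then every sesquilinear pairing on $Y\times Y'$ has the form $(v,v')\mapsto f(av,v')$ for some $a\in G$ with $aY\cap Y'=0$. This follows from Witt's lemma.
\item[(F3)] We have $\ker(y-1)=U_y^\perp$. If $y=aga^{-1}$ with $a\in ZG$, then $(y-1)w=a(ea^{-1}w)$, and $ea^{-1}w\in U$ is determined by the functional $u\mapsto f(au,w)$ on $U$.
\end{enumerate}

\section{Short words}

\begin{lemma}\label{lem:escape}
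If a polynomial of bounded degree in the entries of $a$ and $a^{-1}$ is nonzero at some $a\in G$, then it is nonzero at some $a\in B_{n^{O(1)}}$.
\end{lemma}
\begin{proof}
The polynomial is a linear function of $\pi(a)$, where $\pi$ is a bounded tensor power of $K\oplus V\oplus V^*$. The span of $\pi(B_L)$ increases strictly with $L$ until it equals the span of $\pi(G)$.
\end{proof}

Call a random element $\tau$ \emph{left $S$-invariant} if, for each $s\in S$, the laws of $s\tau$ and $\tau$ are within $\Lambda^{-20}$ in total variation. Right invariance is defined similarly, and \emph{$S$-invariant} means both.

\begin{lemma}\label{lem:folner}
Let $S$ generate $G$, and let $|S|,L\le\Lambda^{O(1)}$. There is a random word in $S^{\pm1}$ of length $\Lambda^{O(1)}$ which is invariant under the words of length at most $L$.
\end{lemma}
\begin{proof}
Assume $1\in S=S^{-1}$, and let $\pi_j$ be the law of a uniformly random word of length $j$. Given $J$, there is $j\le J$ with $H(\pi_{j+1})-H(\pi_j)\le\Lambda/J$. This difference is the average over $s\in S$ of the relative entropy of $s\pi_j$ with respect to $\pi_{j+1}$. By Pinsker's inequality, $s\pi_j$ is within $O((|S|\Lambda/J)^{1/2})$ of $\pi_j$. Take $J$ large and use the triangle inequality and the symmetry of $\pi_j$.
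\end{proof}

\begin{lemma}\label{lem:HN}
Let $G=\gen S$ act linearly on a finite vector space of dimension $m$. Let $\phi$ be a submodular function on subspaces with $|\phi(sY)-\phi(Y)|\le\eps$ for all $s\in S$ and all $Y$, where $\eps>0$. Then some $G$-invariant subspace $Y$ satisfies $\phi(Y)\le\min\phi+\eps m^2$.
\end{lemma}
\begin{proof}
Let $Y$ minimize $\psi=\phi-\eps\dim^2$. For $s\in S$ put $j=\dim(Y+sY)-\dim Y$. Then
\[
2\psi(Y)\le\psi(Y+sY)+\psi(Y\cap sY)\le2\psi(Y)+\eps-2\eps j^2,
\]
so $j=0$.
\end{proof}

Suppose $\tau$ is left $X$-invariant and $Y\le V$. The submodular function $\phi(Y')=\dim Y\dim Y'/n-\E\dim(\tau Y\cap Y')$ vanishes at $0$ and $V$. Lemma~\ref{lem:HN} therefore gives
\begin{equation}\label{eq:meet}
\P(\tau Y\cap Y'\ne0)\le2\dim Y\dim Y'/n\qquad(Y,Y'\le V).
\end{equation}
The same holds in $V^*$.

\begin{lemma}\label{lem:spread}
There is a short symmetric distribution $\nu$ such that
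\[
\P_{a\sim\nu}(\phi(av)\ne0)\ge\rho^{-7}
\]
for all nonzero $v\in V$ and $\phi\in V^*$.
\end{lemma}
\begin{proof}
In this proof $e$ acts on $V$. Let $L_0=n^{O(1)}$ exceed $n$ and suffice for Lemma~\ref{lem:escape} in degree $3$.

Suppose $b$ is right $B_{L_0}$-invariant, and put $\theta(Y)=\P(ebY\ne0)$ for a vector or subspace $Y$. This function is subadditive. If $v\ne0$, then $V$ is spanned by $n$ vectors $\sigma v$ with $\sigma\in B_n$, and $eV$ is spanned by $r$ vectors $g\sigma v-\sigma v$. Hence
\begin{equation}\label{eq:theta}
\theta(v)\ge1/(2n),\qquad\theta(eV)\le3r\,\theta(v).
\end{equation}

Let $\tau$ be short and $B_{L_0}$-invariant, and put $\eps=1/(1000r)$. We claim that some short $a$ satisfies $\P(ea\tau e\ne0)\ge\eps$. Let $\tau_1,\tau_2,\tau_3$ be independent copies of $\tau$, and put $y_i=1+e_i=\tau_ig\tau_i^{-1}$. Let $b$ be short and invariant under a ball containing all values of $\tau$ and of $y_1y_2y_3B_{L_0}$. Let $\theta_0=\theta(v)$ be the least value of $\theta$ on a nonzero vector.

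Suppose the claim fails for every value $a$ of $b$ or $\tau^{-1}$. Then for $i\ne j$ we have $\P(e_ie_j\ne0)\le\eps$. The quantity $o_{ij}=\P_b(ebe_i\ne0,\ ebe_j\ne0)$ satisfies
\[
\E\, o_{ij}\le\eps\,\E\,\theta(\tau eV)\le4r\eps\theta_0.
\]
Using also \eqref{eq:meet}, we can fix the $\tau_i$ so that $e_ie_j=0$ for $i\ne j$, the row spaces of the $e_i$ are independent, and $\sum_{i<j}o_{ij}\le\theta_0/10$. By (F2) and Lemma~\ref{lem:escape}, there is $\sigma\in B_{L_0}$ such that the three vectors $u_i=e_i\sigma v$ are nonzero. Then
\[
\theta(u_1+u_2+u_3)\ge3\theta_0-2\sum_{i<j}o_{ij}\ge2.8\,\theta_0.
\]
But $u_1+u_2+u_3=y_1y_2y_3\sigma v-\sigma v$, so the left side is at most $2\theta_0+2\Lambda^{-20}$. This contradiction proves the claim.

Applying \eqref{eq:theta} to $a\tau$ gives $\P(ea\tau v\ne0)\ge\eps/(3r)$ for all $v\ne0$. Dually, there is a short random $\tau'$, which we take independent of $\tau$, with $\P(\phi\tau'e\ne0)\ge\eps/(3r)$ for all $\phi\ne0$. Choose $\sigma_1,\dots,\sigma_{r^2}\in B_{n^2}$ such that the $e\sigma_je$ span $e\End(V)e$. If both events occur, then $\phi\tau'e\sigma_jea\tau v\ne0$ for some $j$. Expand $e=g-1$. A random one of the $4r^2$ elements $\tau'g^i\sigma_jg^{i'}a\tau$ with $i,i'\in\{0,1\}$ then succeeds with probability $\gg r^{-6}$. Let $\nu$ be its symmetrized law.
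\end{proof}

We now fix some distributions. The subgroups $\gen{D_L}$ increase strictly until they reach $G$, so $G$ has a generating set $T\subseteq D_{2\Lambda}$ with $|T|\le2\Lambda$. Let $\mu_0$ be the law of a $T$-invariant word in $T^{\pm1}$ of length $L_T=\Lambda^{O(1)}$. Let $B_{L_1}$ be a short ball containing the support of $\nu$ and all products of a word of length at most $L_T$ in $T^{\pm1}$ with an element of $B_{2\Lambda}$. Let $\mu$ be the law of the product of a short $B_{L_1}$-invariant element and an independent sample from $\nu$.

If $\tau\sim\mu$, then $\tau$ is left $B_{L_1}$-invariant, and both $\tau$ and $\tau^{-1}$ satisfy the inequality of Lemma~\ref{lem:spread}.

\begin{lemma}\label{lem:span}
Let $0\ne v\in V$, let $\Psi\le V^*$, and let $J\ge\rho^8\dim\Psi$. Let $\tau_1,\dots,\tau_J$ be independent samples from $\mu$, from its inverse, or from $\nu$. With probability at least $1-n^{-10}$, no nonzero element of $\Psi$ vanishes on every $\tau_iv$. The same holds with $V$ and $V^*$ interchanged.
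\end{lemma}
\begin{proof}
While the common annihilator in $\Psi$ is nonzero, a block of $\lfloor\rho^8\rfloor$ samples fails to reduce it with probability $O(\exp(-\rho))$.
\end{proof}

\section{Sums of dilates}

Recall that $d(A,B)=H(A'-B')-\frac12H(A)-\frac12H(B)$, where $A',B'$ are independent copies of $A,B$. We use the following standard facts \cite{Tao,GGMT1}. The distance $d$ is symmetric, satisfies the triangle inequality, and is at least $\frac12|H(A)-H(B)|$. If $d(A,A)=0$, then $A$ is uniform on a coset of a subgroup. Finally, submodularity gives
\begin{equation}\label{eq:KV}
H(A+B+C)+H(A,B,C)\le H(A+B,C)+H(A+C,B)
\end{equation}
for arbitrary $A,B,C$. For independent variables this is the Kaimanovich--Vershik inequality.

\begin{proof}[Proof of Theorem~\ref{thm:pfr}]
Put $\kappa(A)=\max_{\lambda\ne0}d(A,\lambda A)$, and assume $\kappa=\kappa(A)$. It suffices to find $A^*$ with
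\begin{equation}\label{eq:halve}
\kappa(A^*)\le\kappa/2,\qquad d(A,A^*)=O(\kappa).
\end{equation}
Indeed, iterating and passing to a limit gives a variable at distance $O(\kappa)$ from $A$ that is uniform on a coset.

Let $\mathbf A,\mathbf A',\mathbf A''$ be independent columns of independent copies of $A$. For a $b\times a$ matrix $M$ over $\F_p$, define
\[
\cost(M)=H(\mathbf A'-M\mathbf A)-bH(A).
\]
Cost is additive over direct sums and is unchanged by permuting rows or columns. By subadditivity of entropy and \eqref{eq:KV}, it is at most $ab\kappa$. Also
\[
\cost(MM')\le\cost(M)+\cost(M').
\]
To see this, note that $\mathbf A''-MM'\mathbf A$ is determined by each of the pairs $(\mathbf A''-M\mathbf A',\mathbf A'-M'\mathbf A)$ and $(\mathbf A,\mathbf A'')$. Together these pairs determine $(\mathbf A,\mathbf A',\mathbf A'')$, so submodularity applies.

Let $m=2^s$ and let $M$ be an $m\times m$ matrix. Left multiplication by $M$ on $m\times m$ matrices is the direct sum of $m$ copies of $M$. By Strassen's algorithm it equals $P^{\otimes s}DQ^{\otimes s}$ up to permutations, where $P$ is $4\times7$, $Q$ is $7\times4$, and $D$ is diagonal of size $7^s$. The map $Q^{\otimes s}$ is a product of $s$ maps, the $i$th being a direct sum of $7^{i-1}4^{s-i}$ copies of $Q$. The same is true of $P^{\otimes s}$. Thus $m\cost(M)\le(56/3+1)7^s\kappa$, and
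\begin{equation}\label{eq:cost}
\cost(M)\le20(7/2)^s\kappa.
\end{equation}

Now let $M$ be uniform in $\mathrm{GL}_m(p)$, and let $L_1,\dots,L_m$ be the entries of $M\mathbf A$. Put $h_k=H(L_1,\dots,L_k\mid M)$. By symmetry and submodularity, $h_k-kH(A)$ is concave in $k$, and it vanishes at $k=0$ and $k=m$. It is at most $20(7/2)^s\kappa$, by \eqref{eq:cost} applied to $M$ with its last $m-k$ rows replaced by zero. Hence for some $k$,
\[
I:=2h_{k+1}-h_k-h_{k+2}\le160(7/8)^s\kappa.
\]
Fix an absolute $s$ for which $I\le\kappa/36$.

Put $\zeta=(M,L_1,\dots,L_k)$, $B=L_{k+1}$, and $C=L_{k+2}$. The law of $M$ is invariant under row operations. So, conditionally on $\zeta$, the variables $C$ and $B+\lambda C$ all have the same entropy $h=h_{k+1}-h_k$, and $H(C\mid B,\zeta)=h-I$. Let $C'$ be a conditionally independent copy of $C$ given $(B,\zeta)$. Then $H(B,C,C'\mid\zeta)=3h-2I$, so for $\lambda\ne0$ the inequality \eqref{eq:KV} gives
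\[
H(C-\lambda C'\mid B,\zeta)\le H(B+C-\lambda C'\mid\zeta)\le h+2I.
\]

Let $A^*$ be $C$ conditioned on a random value of $(B,\zeta)$. We have shown that $\E\,d(A^*,\lambda A^*)\le3I$ for each $\lambda\ne0$. Moreover $\E\,d(A,A^*)=O(\kappa)$. Indeed, $H(A'-C\mid M)\le H(A)+m\kappa$ by \eqref{eq:KV}, while
\[
H(C\mid B,\zeta)\ge h_m-h_{m-1}\ge H(A)-O(\kappa).
\]
By Markov's inequality, some $A^*$ has $d(A,A^*)=O(\kappa)$ and has $d(A^*,\lambda A^*)$ at most $9I$ on average over $\lambda\ne0$. The triangle inequality through a random dilate of $A^*$ gives $\kappa(A^*)\le18I$. This proves \eqref{eq:halve}.
\end{proof}

\section{Random walks with steps of small degree}

\subsection{Steps}

A \emph{step} consists of a random element $a=\tau a_0$ of $ZG$ and a \emph{label} $\omega$. Here $a_0$ comes with an auxiliary random variable $\omega_0$, and $\tau\sim\mu$ is independent of $(a_0,\omega_0)$. Either $\omega=(\omega_0,\tau)$, or $\omega$ is constant, in which case the step is \emph{plain}. Put $y=aga^{-1}$. When several steps are in play, $\omega$ denotes the list of all their labels.

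The invariance of $\mu$ has the following consequence.
\begin{enumerate}
\item[(I)] Let $\sigma\in B_{L_1}$. Replacing $\tau$ by $\sigma\tau$ in at most $n$ independent steps changes by at most $1$ the entropy, given $\omega$, of any variable with at most $\exp\Lambda$ values that is built from these steps and from independent variables.
\end{enumerate}

For $Y\le W$, let $\Gamma(Y)$ be the entropy, given $\omega$, of the pairing $(u,v)\mapsto f(au,v)$ on $U\times Y$. The function $\Gamma$ is increasing and subadditive. Call $\gamma\ge1$ a \emph{Gram bound} for the step if
\[
\Gamma(U)\le\gamma,\qquad\E\,\Gamma(U_{y'})\le\gamma,
\]
where $y'$ is an independent copy of $y$. A function $P$ of independent variables $A,A'$ satisfies $H(P)\le H(P\mid A)+H(P\mid A')$. So for two independent steps, the pairing of $a|_U$ with $a'|_U$ has entropy at most $2\gamma$ given $\omega$.

Let $z_t=y_t\cdots y_1$ be a product of independent steps. For $w\in\Hom(Y,W)$ put
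\[
F_t(w)=H(z_tw\mid\omega).
\]
This increases with $t$ and depends only on the image of $w$, so we also apply $F_t$ to subspaces and vectors. Likewise we write $\Gamma(w)$ for $\Gamma(wY)$. By (F3),
\begin{equation}\label{eq:walk}
z_tw=w+\sum_{i=1}^ta_iu_i,
\end{equation}
where the maps $u_i\in\Hom(Y,U)$ are determined by the pairings of the $a_j|_U$ with one another and with $w$.

\subsection{When the entropy stops growing}\label{sec:stop}

Fix a step with Gram bound $\gamma$. Let $Y\le W$ have dimension $k\le\rho^2$, and put $M=\Hom(Y,W)$. Let $t\le n/4$ and let $h,\kappa,\Gamma^*>0$, where $t\Gamma^*\le\kappa$ and $\kappa/h$ is smaller than a suitable absolute constant. Call $x\in M$ \emph{tame} if $\Gamma(x)\le\Gamma^*$. Throughout this subsection we assume:
\begin{enumerate}
\item[(H1)] $F_t(x)\ge h$ for every tame injective $x\in M$;
\item[(H2)] some injective $w\in M$ satisfies $F_{3t}(w)\le h+\kappa$ and $\Gamma(w)+t\gamma\le\kappa\Gamma^*/h$.
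\end{enumerate}
In particular $\kappa\ge1$. Given a distribution $N_0$ on $M$, define
\[
\|A\|=H(N_0+A\mid\omega)-H(N_0),
\]
where $N_0$ is sampled independently of $(A,\omega)$. This quantity is nonnegative and translation invariant, and further conditioning can only decrease it. Also
\begin{equation}\label{eq:N1}
H(A\mid\omega)\le H(N_0)+\|A\|,\qquad\|A+B\|\le\|A\|+H(B\mid\omega).
\end{equation}

\begin{lemma}\label{lem:N0}
There are a tame injective $x\in M$ and a value of the labels such that, if $N_0$ is the law of $z_tx$ given these labels, then
\[
H(N_0)=h+O(\kappa),\qquad\|z_tx\|=O(\kappa),\qquad\|z_{2t}x\|=O(\kappa).
\]
The norms are computed with fresh steps and labels.
\end{lemma}
\begin{proof}
All entropies in this paragraph are conditional on $\omega$. Let $x=z_tw$, $A=(z-1)x$, and $A'=(z'-1)x$, where $z,z'$ are further independent walks, of lengths $t$ and $t'\in\{t,2t\}$. The family $\mathcal G$ of pairings of all these steps with one another and with $w$ has entropy at most $16t^2\gamma+4t\Gamma(w)=O(\kappa)$. By \eqref{eq:walk}, each of $x,A,A'$ is a function of $\mathcal G$ and its own block of steps, and the three blocks are independent. Hence
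\[
H(x,A,A')\ge H(x)+H(A)+H(A')-O(\kappa).
\]
Now \eqref{eq:KV}, (H1), and (H2) give
\[
H(A+A'\mid x)\le H(x+A+A')\le H(x+A)+H(x+A')-H(x)+O(\kappa)\le h+O(\kappa).
\]
Since $\E\,\Gamma(x)\le\Gamma(w)+t\gamma$, the map $x$ is tame with probability at least $1-\kappa/h$. Therefore
\[
h-\kappa\le H(A\mid x)\le F_{2t}(w)\le h+\kappa.
\]

For each value of $x$ and of the labels of $z$, let $N_0$ be the conditional law of $zx$. We have shown that $\E\|z_{t'}x\|=O(\kappa)$ and $\E H(N_0)\le h+\kappa$. When $x$ is tame, \eqref{eq:N1} gives $H(N_0)\ge h-\|z_tx\|$. So $\E|H(N_0)-h|=O(\kappa)$, and Markov's inequality finishes the proof.
\end{proof}

Fix such $x$ and $N_0$, and put $N=z_tx$. Then $H(N\mid\omega)\ge h$ and $\|N\|=O(\kappa)$. The triangle inequality and \eqref{eq:KV} give $H(N_0\pm N_0')\le H(N_0)+O(\kappa)$ for independent samples $N_0,N_0'$. For arbitrarily dependent $A,B$, the mutual information (given $\omega$) between $(A,B)$ and $(N_0+A,N_0'+B)$ is at most $\|A\|+\|B\|$. By data processing,
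\begin{equation}\label{eq:N2}
\|A\pm B\|\le\|A\|+\|B\|+O(\kappa).
\end{equation}
If $\xi$ is an automorphism of $M$ and $A,B$ are independent, the triangle inequality gives $H(N_0+\xi B)\le H(N_0+\xi A)+H(B-A)-H(A)$. With \eqref{eq:N1} and \eqref{eq:N2} this yields
\begin{equation}\label{eq:N3}
\|\xi B\|\le\|\xi A\|+\|A\|+\|B\|+h-H(A\mid\omega)+O(\kappa).
\end{equation}

Call an element of $M$ \emph{large} if its rank is at least $k/20$. Let $h_0$ be the logarithm of the number of elements that are not large. Then $h_0\le0.06k\Delta$, and $h_0=0$ if $k=1$. By a \emph{difference} we mean a variable $z'x-z''x$, where each of $z',z''$, together with its labels, is a copy of $z_t$. The two copies may depend on one another, but each must be independent of any labels in $\omega$ other than its own.

\begin{lemma}\label{lem:value}
There is an absolute constant $C_0$ with the following property. Let $s$ be a difference with $H(s\mid\omega)\ge h_0+h/5$. Then $s$ takes a large tame value $s_0$ with $\|z_ts_0\|\le C_0\kappa$. If $\xi$ is an automorphism of $M$ and $\xi s$ is also a difference, we may require $\|z_t\xi s_0\|\le C_0\kappa$ as well.
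\end{lemma}
\begin{proof}
By \eqref{eq:N2} and Lemma~\ref{lem:N0}, $\|s\|=O(\kappa)$ and $\|z_ts\|=O(\kappa)$, where $z_t$ is a fresh walk. Conditioning on whether $s$ is large and using \eqref{eq:N1}, we get
\[
H(s\mid\omega)\le\log2+h_0+\P(s\text{ is large})H(N_0)+\|s\|.
\]
So $s$ is large with probability at least $1/6$. By \eqref{eq:walk}, $\E\,\Gamma(s)\le2t\gamma$, so $s$ is tame with probability at least $1-2\kappa/h$. The average of $\|z_ts_0\|$ over the values $s_0$ of $s$ is at most $\|z_ts\|$, and likewise for $\xi s$. Apply Markov's inequality.
\end{proof}

\begin{lemma}\label{lem:rigid}
Suppose $h_0\le h/2$. Let $\kappa_1\ge\kappa$, with $\kappa_1/h$ sufficiently small. Suppose every large tame $s_0$ with $\|z_ts_0\|\le C_0\kappa$ satisfies $F_t(s_0)\ge h-\kappa_1$. Then for some $Y_0\le Y$,
\[
d\bigl(N_0,\{s\in M:s|_{Y_0}=0\}\bigr)=O(\kappa_1).
\]
\end{lemma}
\begin{proof}
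Let $\xi$ be an element of $\F_p^*$ or a word of length at most $L_T$ in $T^{\pm1}$. We first prove that
\begin{equation}\label{eq:gap}
\|\xi N\|\le h/10\quad\Longrightarrow\quad\|\xi N\|=O(\kappa_1).
\end{equation}
Let $N_1,N_2$ be independent copies of $N$. By \eqref{eq:N1} and \eqref{eq:N2}, $H(N_1+\xi N_2\mid\omega)\le1.1h+O(\kappa)$. Hence $H(N_2\mid N_1+\xi N_2,\omega)\ge0.8h$. Resample the steps conditionally independently given $(N_1+\xi N_2,\omega)$, obtaining $N_1',N_2'$. Then $s=N_2-N_2'$ and $\xi s=N_1'-N_1$ are differences, and $H(s\mid\omega)\ge0.8h$.

Take $s_0$ from Lemma~\ref{lem:value}. Since $\xi z_ts_0=(\xi z_t\xi^{-1})\xi s_0$, property (I) gives $\|\xi z_ts_0\|=O(\kappa)$. Now \eqref{eq:N3} with $A=z_ts_0$ and $B=N$ proves \eqref{eq:gap}.

Next, $\|(\lambda+1)N\|\le\|\lambda N\|+O(\kappa)$ for $\lambda\in\F_p$, by \eqref{eq:N2}. Suppose $b\in T^{\pm1}$ and $\xi$ is a word. By \eqref{eq:walk}, $(b-1)\xi N$ is determined by the pairings of the steps with one another, with $x$, and with $\xi^{-1}U_b$. The last space has the form $\sigma U$ with $\sigma\in B_{L_1}$. Using (I), we find
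\[
H((b-1)\xi N\mid\omega)\le t^2\gamma+t\Gamma^*+t(\gamma+1)=O(\kappa).
\]
Thus $\|b\xi N\|\le\|\xi N\|+O(\kappa)$. Starting from $\xi=1$ and applying \eqref{eq:gap} after each move, we get $\|\xi N\|=O(\kappa_1)$ for every $\xi$ under consideration. By \eqref{eq:N3} with $A=N$ and $B=N_0$, also $\|\xi N_0\|=O(\kappa_1)$.

Theorem~\ref{thm:pfr} now gives a subgroup $E\le M$ with $d(N_0,E)=O(\kappa_1)$. It follows that $d(E,\xi E)=O(\kappa_1)$ for every word $\xi$ as above. On $\F_p$-subspaces of $M$, consider the function
\[
\phi(E')=\E_{\xi\sim\mu_0}d(E',\xi E)=\tfrac12\log|E'|+\tfrac12\log|E|-\E\log|E'\cap\xi E|.
\]
It is submodular, and an element of $T$ changes it by at most $\Lambda^{-18}$. Lemma~\ref{lem:HN} gives a $G$-invariant $E'$ with
\[
d(E',E)=\phi(E')\le\phi(E)+1=O(\kappa_1).
\]
Apply (F1).
\end{proof}

\subsection{Vectors}

\begin{proposition}\label{prop:vectors}
There is an absolute constant $0<\beta\le1/100$ with the following property. Consider a step with label $(\omega_0,\tau)$ and Gram bound $\gamma\le n^{-1/25}\eta$. Suppose that, given $\omega_0$, the restriction $a_0|_{U\cap V}$ has entropy at least $\eta$ and takes at most $\exp(n\eta)$ values. Then
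\[
F_t(v)\ge\min(0.9\Delta,\ \rho^{-O(1)}t^\beta\eta)
\]
for all $t\le n^\beta$ and all nonzero $v\in V$ with $\Gamma(v)\le\gamma$. In the linear case the same holds with $V^*$ in place of $V$.
\end{proposition}
\begin{proof}
Let $0\ne v\in V$, and take $J=\lceil\rho^9\rceil$ independent samples $\tau_i\sim\mu$. By Lemma~\ref{lem:span}, the vectors $u_i=ea_0^{-1}\tau_i^{-1}v$ span $U\cap V$ with probability at least $1-n^{-10}$. In that event the $u_i$ and $a_0u_i$ determine $a_0|_{U\cap V}$. Given $(\omega_0,\tau_i)$, these two vectors have entropy at most $\Gamma(v)$ and $F_1(v)$ respectively. Hence
\begin{equation}\label{eq:start}
F_1(v)\ge\eta/(2J)-\Gamma(v).
\end{equation}

Let $\eps$ be a small absolute constant, and let $3^I\le t<3^{I+1}$. For $0\le i\le I$ put
\[
\Gamma_i=3^I(2/\eps)^{I-i}\gamma,\qquad d_i=\min\{F_{3^i}(v):0\ne v\in V,\ \Gamma(v)\le\Gamma_i\}.
\]
The sequence $d_i$ is increasing. If $\beta$ is small enough in terms of $\eps$, then $3^I\Gamma_0\le n^{-1/50}\eta$. So \eqref{eq:start} gives $d_0\ge\eta/(3J)$, and $3^i\Gamma_i\le\eps d_0$ for every $i$.

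Suppose $d_{i+1}\le(1+\eps)d_i$. Then the hypotheses of Section~\ref{sec:stop} hold at time $3^i$, with $Y$ a line in $V$, $h=d_i$, $\kappa=\eps h$, and $\Gamma^*=\Gamma_i$. Every large element of $M$ is injective, so Lemma~\ref{lem:rigid} applies with $\kappa_1=\kappa$. It shows that $h$ is within $O(\eps h)$ of $0$ or $\Delta$, which forces $h\ge0.9\Delta$. Therefore $d_I\ge\min(0.9\Delta,(1+\eps)^Id_0)$, and the proposition follows on taking $\beta\le\log_3(1+\eps)$.
\end{proof}

\subsection{Subspaces}

\begin{proposition}\label{prop:frames}
Suppose a plain step satisfies $F_{t_0}(v)\ge0.9\Delta$ for all pure $v$, where $t_0\le\rho^{O(1)}$. Then there is $t\le\rho^{O(1)}$ such that $F_t(Y)\ge0.99\Delta\dim Y$ for all $Y\le W$ of dimension at most $k_0=2r+2$.
\end{proposition}
\begin{proof}
Let $\Theta_t$ be the least number such that
\begin{equation}\label{eq:Theta}
F_t(Y)\ge(j-\Theta_tj^2)\Delta\qquad(1\le j=\dim Y\le k_0).
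\end{equation}
Then $\Theta_t\le1$. We show that for a small absolute constant $\eps$ we have $\Theta_{3t}\le(1-\eps)\Theta_t$ whenever $t_0\le t\le\rho^{O(1)}$ and $\Theta_t\ge1/(100k_0)$. After $O(\log k_0)$ triplings this gives $\Theta_t\le1/(100k_0)$, as required.

Suppose otherwise. Write $\Theta=\Theta_t$, let $Y$ attain $\Theta_{3t}$, and put
\[
k=\dim Y,\qquad h=(k-\Theta k^2)\Delta,\qquad\kappa=\eps\Theta k^2\Delta,\qquad\Gamma^*=\kappa/t.
\]
Then $F_{3t}(Y)\le h+\kappa$. We have $\Theta k\le0.8$. For $k=1$ this follows from the hypothesis. For $k\ge2$, comparing with a subspace of dimension $j=\lfloor k/2\rfloor$ gives $\Theta((1-\eps)k^2-j^2)\le k-j$, which implies it. Hence $h\ge k\Delta/5$, $\kappa\le4\eps h$, and $h_0\le0.3h$.

All the relevant values of $\Gamma$ are at most $\rho^{O(1)}\log q$, whereas $\kappa\Gamma^*/h\ge\rho^{-O(1)}n\log q$. So (H1) and (H2) hold, and every element of $M$ is tame. Since the step is plain, $N_0$ is the law of $N=z_tx$.

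If $k=1$, Lemma~\ref{lem:rigid} with $\kappa_1=\kappa$ gives $h\ge\Delta-O(\kappa)$. This says $\Theta=O(\eps\Theta)$, a contradiction. So assume $k\ge2$.

Let $s_0$ be large with $\|z_ts_0\|\le C_0\kappa$, and let $j$ be the dimension of its kernel $Y_1$. As $z_ts_0$ vanishes on $Y_1$, the chain rule and \eqref{eq:Theta} give
\[
h+O(\kappa)\ge H(N_0+z_ts_0)\ge F_t(xY_1)+F_t(s_0)\ge h+2\Theta j(k-j)\Delta.
\]
Therefore $j(k-j)=O(\eps k^2)$. Since $k-j\ge k/20$, we conclude that
\begin{equation}\label{eq:corank}
\dim\ker s_0=O(\eps k).
\end{equation}
In particular $F_t(s_0)\ge h-O(\eps k\Delta)$, so Lemma~\ref{lem:rigid} applies with $\kappa_1=O(\eps k\Delta)$.

The resulting subspace $Y_0$ satisfies
\[
H(N|_{Y_0})=O(\eps k\Delta),\qquad H(N)\ge(k-\dim Y_0-O(\eps k))\Delta.
\]
But $H(N|_{Y_0})\ge\Delta\dim Y_0/5$ by \eqref{eq:Theta}. Hence $H(N)\ge(1-O(\eps))k\Delta$.

Choose $Y_2\le Y$ of dimension $\lceil k/2\rceil$. Let $s$ be the difference of two copies of $N$ that are conditionally independent given their common restriction to $Y_2$. Then
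\[
H(s)\ge H(N)-\lceil k/2\rceil\Delta\ge0.3k\Delta\ge h_0+h/5.
\]
Lemma~\ref{lem:value} gives a large $s_0$ which vanishes on $Y_2$ and has $\|z_ts_0\|\le C_0\kappa$. This contradicts \eqref{eq:corank}.
\end{proof}

\section{Prescribing pairings}

To use Proposition~\ref{prop:vectors} we need a step whose entropy is much larger than its Gram bound. We construct one by conditioning.

\begin{lemma}\label{lem:scalar}
For every conjugate $y$ of $g$ there is a set $S_y\subseteq D_{n^{O(1)}}$ of size at most $6r^2$ such that any $b\in G$ commuting with $g$, $y$, and $S_y$ agrees on $U+U_y$ with an element of $Z$.
\end{lemma}
\begin{proof}
Let $y_i=a_iga_i^{-1}$ for $0\le i\le3$, with $y_0$ and $y_3$ given. On $V$ we have
\[
\prod_{i=0}^3(y_i-1)=a_0(ea_0^{-1}a_1)(ea_1^{-1}a_2)(ea_2^{-1}a_3)ea_3^{-1}.
\]
By (F2) we can choose $a_1$, with $a_1U\cap a_3U=0$, and then $a_2$, so that the three brackets restrict to prescribed endomorphisms of $eV$. So these products fill $(y_0-1)\End(V)(y_3-1)$. Apply Lemma~\ref{lem:escape} to $a_1$ and $a_2$ in turn. This shows that the space is spanned by $r^2$ such products with $a_1,a_2\in B_{n^{O(1)}}$.

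An element commuting with this space acts as a scalar $\lambda$ on $[V,y_0]$ and as $\lambda^{-1}$ on $[V^*,y_3]$. Take $(y_0,y_3)$ to be $(y,g)$, $(g,g)$, and $(g,y)$. The three scalars agree, and when $W=V$ the invariance of $f$ forces $\lambda\in Z$.
\end{proof}

\begin{lemma}\label{lem:products}
Let $B_L$ contain the support of $\mu$, let $D\subseteq D_L$, and let $m\le n/(100r^2)$. Suppose that either
\begin{enumerate}
\item[(a)] no subspace of $V$ of dimension at most $mr$ contains $[V,y]$ for more than $|D|^{1/2}$ elements $y\in D$, or
\item[(b)] $m\le n^{1/10}$.
\end{enumerate}
Then there are at least $\exp(m(\frac13\log|D|-1))$ products of $m$ elements of $D_{2L}$.
\end{lemma}
\begin{proof}
Take independent $\tau_1,\dots,\tau_m\sim\mu$. Assume (a). Let $y_i$ be uniform in $\tau_iD\tau_i^{-1}$, and put $z=y_1\cdots y_m$. By \eqref{eq:meet}, with probability at least $49/50$ the row space of $y_i-1$ meets the sum of the other row spaces trivially. Since $z-1=\sum_jy_1\cdots y_{j-1}(y_j-1)$, in that event
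\[
y_1\cdots y_{i-1}[V,y_i]\le[V,z].
\]
So, given the $\tau_j$,
\[
H(y_i\mid z,y_1,\dots,y_{i-1})\le\log2+0.52\log|D|.
\]
The chain rule gives $H(z)\ge m(0.48\log|D|-\log2)$.

Now assume (b), and suppose (a) fails for a subspace $Y$. By \eqref{eq:meet} we can fix the $\tau_i$ so that the spaces $\tau_iY$ are independent. The elements $y$ with $[V,y]$ inside a given subspace form a subgroup. It follows that a product $y_1\cdots y_m$ with $[V,y_i]\le\tau_iY$ determines its factors. This gives at least $|D|^{m/2}$ products.
\end{proof}

\begin{proposition}\label{prop:large}
There is $L=\Lambda^{O(1)}$ such that $\log|D_L|\ge\Delta/2$.
\end{proposition}
\begin{proof}
\emph{A first bound.} Let $m=\lceil n^{1/4}\rceil$, and let $y_i=\tau_ig\tau_i^{-1}$ for $i\le m$, with independent $\tau_i\sim\mu$. Fix $0\ne v_0\in eV$, and put $v_i=y_i^{\delta_i}v_{i-1}$, where the $\delta_i$ are independent uniform bits. The spaces $eV,[V,y_1],\dots,[V,y_m]$ are independent with probability at least $1-n^{-2/5}$. Also $y_i$ moves $v_{i-1}$ with probability at least $\rho^{-7}$. So we can fix the $\tau_i$ so that the spaces are independent and the expected number of $i$ for which $y_i$ moves $v_{i-1}$ is at least $m\rho^{-7}/2$.

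Now $v_m$ determines every increment $v_i-v_{i-1}$, so $H(v_m)\ge n^{1/5}$. If $z=y_m^{\delta_m}\cdots y_1^{\delta_1}$, then $v_m$ is the unique vector of $zeV$ congruent to $v_0$ modulo $\sum_i[V,y_i]$. So it is determined by $zgz^{-1}$. Hence $\log|D_L|\ge n^{1/5}$ for some $L=\Lambda^{O(1)}$.

From now on let $L$ be at least this value and at least all the radii fixed earlier. Put $h=\log|D_L|$, $h'=\log|D_{nL}|$, and $\delta=\beta^2/2$. We prove that
\begin{equation}\label{eq:boost}
h'\ge\min(n^\delta h,\Delta/2).
\end{equation}
Iterating this $O(1+\log\Lambda/\log n)$ times proves the proposition. We may assume $h'<n^\delta h$.

\emph{Construction of a step.} Let $m=\lfloor n^{1/10}\rfloor$ and $k=\lfloor n^{1/20}\rfloor$. By Lemma~\ref{lem:products}(b) there is a set $S$ of products of $m$ elements of $D_{2L}$ with $mh/4\le\log|S|\le mh$. Let $z$ be uniform in $S$. Choose representatives for the orbits of $Z$ on injective maps $U\to W$, and let $\hat z\in Zz$ be such that $\hat z^{-1}|_U$ is a representative. With independent $\tau_0,\tau\sim\mu$, put
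\[
a_0=\hat z\tau_0,\qquad a=\tau a_0,\qquad y=aga^{-1}.
\]

Let $b_1,\dots,b_k$ be independent of one another and of these variables. Each is distributed, with equal probabilities, as $\tau'^{-1}g\tau'$ or as $\tau'^{-1}y'\tau'$, where $\tau'\sim\mu$ and $y'$ is an independent copy of $y$. Define
\[
\omega^{(j)}=\bigl(\tau_0,\ b_1,\dots,b_j,\ \hat z^{-1}|_{U_{b_1}},\dots,\hat z^{-1}|_{U_{b_j}}\bigr),\qquad\Xi_j=H(a_0|_U\mid\omega^{(j)}).
\]
By Lemma~\ref{lem:scalar}, given $b_i$, the map $\hat z^{-1}|_{U_{b_i}}$ is determined by the conjugates $z^{-1}bz$ for $b\in\{g,b_i\}\cup S_{b_i}$. These lie in $D_{nL}$. Hence
\[
H(z\mid\omega^{(k)})\ge\log|S|-O(kr^2h')\ge0.9\log|S|.
\]

Let $W_0$ be the sum of $J=\lceil m\rho^{10}\rceil$ independent copies of $\tau_0U$. By Lemma~\ref{lem:span}, with probability at least $0.99$ we have
\[
\dim(W_0\cap V)>2mr,\qquad U_z\cap W_0^\perp=0.
\]
In this event $\hat z|_{W_0}$ determines $z$. Indeed, two candidates differ on $W_0\cap V$ by a scalar, which must be $1$ because their quotient has degree at most $2mr$. So $z|_{W_0}$ is determined. Then so is $U_z=(z-1)W_0$, and $W=W_0+U_z^\perp$. It follows that $J\Xi_k\ge0.8\log|S|$. Thus
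\[
\rho^{-11}h\le\Xi_k\le\dots\le\Xi_0\le mh,
\]
and there is $j<k$ with $\Xi_j-\Xi_{j+1}\le\Xi_j(\log n)/k$.

Give the step the label $(\omega^{(j)},\tau)$, and put $\eta=\Xi_j/2$. The pairing $P$ of $a_0|_U$ with $U_{b_{j+1}}$ is determined by $(a_0|_U,b_{j+1})$. It is also determined by $\omega^{(j+1)}$, because $f(a_0u,v)=f(\tau_0u,\hat z^{-1}v)$. By the choice of the law of $b_{j+1}$,
\[
\tfrac12\bigl(\Gamma(U)+\E\,\Gamma(U_{y'})\bigr)=H(P\mid\omega^{(j)},b_{j+1})\le\Xi_j-\Xi_{j+1}.
\]
So $\gamma=n^{-1/25}\eta\ge1$ is a Gram bound.

\emph{Growth.} The restriction of $a_0$ to the part of $U$ in some summand of $W$ has conditional entropy at least $\eta$, and it takes at most $|S|$ values given $\omega^{(j)}$. Apply Proposition~\ref{prop:vectors} to a nonzero vector $v$ in this part of $U$, with $t=\lfloor n^\beta\rfloor$. We get
\[
F_t(v)\ge\min(0.9\Delta,\ \rho^{-O(1)}n^{\beta^2}\eta).
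\]

Finally, take $J'=\lceil\rho^{10}\rceil$ independent samples $\sigma_i\sim\nu$. By Lemma~\ref{lem:span}, with probability at least $1-2n^{-10}$ no nonzero vector of $z_tU$ is perpendicular to every $\sigma_iU$. In that event $z_tv$ is determined by $z_tgz_t^{-1}\in D_{nL}$ and the pairings of $z_tv$ with the $\sigma_iU$. By \eqref{eq:walk} and (I), these pairings have conditional entropy $O(J't^2\gamma)$. Also $z_tv$ takes at most $|S|^t$ values given the labels. Hence
\[
F_t(v)\le h'+n^{-1/100}\eta.
\]
Since $\rho^{-12}h\le\eta\le r\Delta$, this proves \eqref{eq:boost}.
\end{proof}

We can now prove a version of (F2) for short elements.

\begin{proposition}\label{prop:witt}
Let $Y,Y'\le W$ with $\dim Y\le2r+2$ and $\dim Y'\le\sqrt n$. Every sesquilinear pairing on $Y\times Y'$ has the form $(v,v')\mapsto f(av,v')$ for some short $a$ with $aY\cap Y'=0$.
\end{proposition}
\begin{proof}
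There are at most $q^{r^2}$ conjugates $y$ of $g$ with a given $U_y$. By Proposition~\ref{prop:large}, after interchanging $V$ and $V^*$ if necessary, there are at least $\exp(\Delta/5)$ short conjugates with distinct spaces $[V,y]$. They satisfy hypothesis (a) of Lemma~\ref{lem:products} with $m=\lfloor n/(100r^2)\rfloor$, because a space of dimension $mr$ has at most $q^{mr^2}$ subspaces of dimension $r$. So there is a short ball $B$ with $\log|B|\ge m\Delta/20$.

Let $b$ be uniform in $B$, and let $\tau_0\sim\mu$ be independent of $b$. Consider the step with $a_0=b\tau_0$ and $\omega_0=\tau_0$. By Lemma~\ref{lem:span}, $\lceil n\rho^8\rceil$ copies of $\tau_0(U\cap V)$ span $V$ with high probability. Hence
\[
H(a_0|_{U\cap V}\mid\omega_0)\ge\rho^{-11}\Delta,
\]
and likewise for $V^*$ in the linear case. Trivially $\gamma=4r^2\log q$ is a Gram bound, and $\Gamma(v)\le\gamma$ for all pure $v$. Proposition~\ref{prop:vectors} gives $F_{t_0}(v)\ge0.9\Delta$ for all pure $v$, where $t_0=\rho^{O(1)}$. Forgetting the labels only increases $F_{t_0}$. So Proposition~\ref{prop:frames} gives a short random element $z$ with
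\[
H(z|_{Y_1})\ge0.99j\Delta\qquad(j=\dim Y_1\le2r+2).
\]

For each such $Y_1$, the values of $z|_{Y_1}$ with probability greater than $\exp(-0.9j\Delta)$ have total probability at most $1/2$. Let $b'$ be a product of $\lceil2\Lambda\rceil$ independent copies of $z$, and split according to the first copy that takes a value outside this exceptional set. Further copies cannot increase the largest point mass. So every value of $b'|_{Y_1}$ has probability at most $3\exp(-0.9j\Delta)$.

Let $a=b_1^{-1}b_2$, where $b_1,b_2$ are independent copies of $b'$. Fix a nontrivial additive character $\chi$ of $K$. A nontrivial character of the group of pairings on $Y\times Y'$, evaluated at the pairing defined by $a$, has the form
\[
\chi\Bigl(\sum_{i=1}^jf(b_2v_i,b_1v_i')\Bigr)\qquad(1\le j\le\dim Y).
\]
Here $(v_i)$ and $(v_i')$ are linearly independent families of pure vectors, with $v_i$ and $v_i'$ in dual summands. By Cauchy--Schwarz and Parseval, its expectation has modulus at most
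\[
\exp(j\Delta/2)\cdot3\exp(-0.9j\Delta)\le3q^{-0.4n}.
\]
There are only $q^{O(r\sqrt n)}$ characters, even if we allow $\dim Y'\le2\sqrt n$. So every pairing occurs with positive probability.

To arrange $aY\cap Y'=0$, choose $Y''\le Y'^\perp$ with $Y''\cap Y'=0$ that admits a nondegenerate pairing with $Y$, and prescribe that pairing as well.
\end{proof}

\section{Bounding the diameter}

We now prove Theorem~\ref{thm:main}. If $G$ is not orthogonal, it suffices by Theorem~\ref{thm:E} to find a short transvection.

Suppose $G=\SL_n(q)$. By Proposition~\ref{prop:witt} there is a short conjugate $g'=1+e'$ of $g$ such that, on $V$, the map $ee'$ has rank one and $e'e=0$. Then $gg'-g'g$ has rank one, so the commutator of $g$ and $g'$ is a transvection.

From now on $W=V$. Put $\varepsilon=-1$ in the symplectic case and $\varepsilon=1$ otherwise. If $\gen{u,v}$ is totally singular, define
\[
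R(u,v):x\mapsto x+f(x,v)u-\varepsilon f(x,u)v.
\]
We call this a \emph{Siegel element} if $u,v$ are independent. Direct calculation gives $R(u,v)=R(v,-\varepsilon u)$ and $aR(u,v)a^{-1}=R(au,av)$. Moreover $R(u,v)R(u,v')=R(u,v+v')$ when $f(v,v')=0$.

\begin{lemma}
Some Siegel element is short.
\end{lemma}
\begin{proof}
Let $a_1=1$, and choose a short $a_2$ such that $U_1=U$ and $U_2=a_2U$ pair with rank one. By Proposition~\ref{prop:witt}, choose in turn short elements $a_1',a_2'$ with $a_i'|_U=a_i|_U+\delta_i$, where $\delta_i$ is injective with image $P_i$. We require that $P_1$ is perpendicular to $U_1+U_2$ and meets it trivially, and that the same holds for $P_2$ and $U_1+U_2+P_1$. As $a_i$ and $a_i'$ are isometries, $P=P_1\oplus P_2$ is totally singular.

Put
\[
k_i=(a_iga_i^{-1})^{-1}(a_i'ga_i'^{-1})=1+\alpha_i.
\]
Both conjugates fix $P$ pointwise, so $\alpha_iP=0$ and $\alpha_iV\le P^\perp$. By (F3), $\alpha_iv=\delta_iea_i^{-1}v$ for $v\in P^\perp$. Since $k_i$ is an isometry,
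\[
f(\alpha_ix,v)=-f(x,\alpha_iv)\qquad(x\in V,\ v\in P^\perp).
\]
It follows that $\alpha_2V+P=U_2+P$ and $\alpha_2P_2^\perp\le P$, and that $\alpha_2\alpha_1$ is the adjoint of $\alpha_1\alpha_2$. Thus $\alpha_1\alpha_2$ has rank one, and it has the form $x\mapsto f(x,d_2)d_1$ with $0\ne d_i\in P_i$. Therefore
\[
k_1k_2k_1^{-1}k_2^{-1}=1+\alpha_1\alpha_2-\alpha_2\alpha_1=R(d_1,d_2).\qedhere
\]
\end{proof}

Call $u$ \emph{reachable} if some Siegel element $R(u,v)$ is short. Then $v$ is reachable too, as are the nonzero multiples of $u$ and its images under short elements. We nest the constructions below only a bounded number of times, so all exponents remain absolute.

\begin{lemma}\label{lem:reach}
Let $u$ be reachable.
\begin{enumerate}
\item Let $u\in Y\le V$ with $\dim Y\le10$, and let $\psi\in Y^*$ vanish at $u$. Then there is $b\notin Y$ such that $R(u,b)$ is a short Siegel element and $f(\cdot,b)|_Y=\psi$.
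\item If $w\in u^\perp\smallsetminus\gen u$ is reachable, then $R(u,\lambda w)$ is short for all $\lambda\in K$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $R(u,v)$ be short, and suppose first that $v\notin Y$. By Proposition~\ref{prop:witt} there is a short Siegel element $R(b,b')$ with
\[
f(\cdot,b)|_Y=\psi,\qquad f(v,b)=f(u,b')=0,\qquad f(v,b')=1,
\]
and with $b$ outside any given subspace of bounded dimension. It fixes $u$ and sends $v$ to $v+b$. So $R(u,b)=R(u,v+b)R(u,v)^{-1}$ is short. If $v\in Y$, first run this construction with $\gen u$ in place of $Y$, to replace $v$ by a vector outside $Y$.

(2) By (1), choose a short $R(u,b)$ with $b\perp w$ and $b\notin\gen{u,w}$. Then choose a short $R(w,b')$ with $f(u,b')=0$ and $f(b,b')=\lambda$. The latter fixes $u$ and sends $b$ to $b+\lambda w$. Conclude as in (1).
\end{proof}

Fix a reachable $u$. By Lemma~\ref{lem:reach}(1), the reachable vectors in $u^\perp$ lie in no hyperplane of $u^\perp$ containing $u$. So there is a basis $w_1,\dots,w_{n-2}$ of $u^\perp/\gen u$ consisting of reachable vectors, and all the elements $R(u,\lambda w_i)$ are short.

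\emph{Orthogonal case.} Let $Q_u$ be the unipotent radical of the stabilizer of $\gen u$. It is isomorphic to $u^\perp/\gen u$, and $R(u,v)$ corresponds to $v$. So each element of $Q_u$ is a product of $n-2$ short elements, and $Q_u$ is short. It acts transitively on the singular points not perpendicular to $u$.

Given any singular $w\ne0$, Proposition~\ref{prop:witt} gives short $b_1,b_2$ such that neither $b_1w$ nor $b_2u$ is perpendicular to $u$. Then some element of $b_2^{-1}Q_ub_1$ sends $\gen w$ to $\gen u$, so $Q_w$ is short. Thus all Siegel elements are short. By Liebeck and Shalev \cite[Theorem 1.1]{LS}, every element of a finite nonabelian simple group of order $N$ is a product of $O(\log N)$ elements of any given nontrivial conjugacy class. Applying this to $G/Z(G)$ finishes this case.

\emph{Unitary case, and symplectic case in odd characteristic.} For singular $v,v'\in u^\perp$, the commutator of $R(u,v)$ and $R(u,v')$ is
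\[
x\mapsto x\pm\bigl(f(v,v')-f(v',v)\bigr)f(x,u)u.
\]
Choose $i,j$ with $f(w_i,w_j)\ne0$, and take $v=w_i$ and $v'=\lambda w_j$. For suitable $\lambda$ this is a short transvection.

\emph{Symplectic case in characteristic $2$.} Write $t_\alpha$ for the map $x\mapsto x+\alpha f(x,u)u$. For $v,v'\in u^\perp$ we have
\[
R(u,v)R(u,v')=R(u,v+v')\,t_{f(v,v')}.
\]
Choose a reachable $u'$ with $f(u,u')=1$, using Proposition~\ref{prop:witt}. Let $Q$ be the quadratic form with polarization $f$ that vanishes on the basis $u,u',w_1,\dots,w_{n-2}$. If $w\equiv\sum_i\lambda_iw_i\pmod{\gen u}$, then
\[
\prod_iR(u,\lambda_iw_i)=R(u,w)\,t_{Q(w)}.
\]
By Lemma~\ref{lem:reach}(2), it therefore suffices to find a reachable vector in $u^\perp$ on which $Q$ is nonzero.

Since $G$ is transitive on nonzero vectors, Lemma~\ref{lem:escape} gives a reachable $w\notin\gen{u,u'}$ with $Q(w)\ne0$. By Lemma~\ref{lem:reach}(1) there is a short $R(u',b)$ with $b\perp u,u'$ and $f(w,b)=f(w,u)$. If $Q(b)\ne0$, then $b$ is the required vector. Otherwise $R(u',b)$ preserves $Q$, and the reachable vector $R(u',b)w$ lies in $u^\perp$ and has nonzero $Q$-value.

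This proves Theorem~\ref{thm:main}.\qed

\end{document}
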